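\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\D}{\Delta}
\newcommand{\sg}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]

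\title{Painlev\'e and Schlesinger equations from\\ conformal blocks with $c=1-6(p-p')^2/pp'$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At $c=1$ the Fourier series of Virasoro conformal blocks is the tau function of the rank $2$ Schlesinger equations. We find the counterpart of this fact for every central charge $c=1-6(p-p')^2/pp'$ and any number $n$ of points on the sphere. There are $(pp')^{n-3}$ Fourier series. For generic parameters we prove that they form a basis of solutions of a holonomic linear system, whose coefficients are rational in a solution of the same rank $2$ Schlesinger equations. The proof characterizes these series by a Riemann--Hilbert problem.

For $p'=1$, $n=4$ we write the equation explicitly. We show that the Wronskian of the $p$ Fourier series is the Painlev\'e VI tau function, up to an elementary factor.
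\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Motivation.}
The formula of Gamayun, Iorgov and Lisovyy \cite{GIL12}, proven in \cite{ILT14}, \cite{BS14}, \cite{GL16}, expresses the Painlev\'e VI tau function through $c=1$ conformal blocks:
\begin{equation}\label{eq:GIL}
\tau_{\mathrm{VI}}(t)=\sum_{m\in\Z}s^m\cZ_{c=1}(\sg+m|t).
\end{equation}
The same formula holds for the rank $2$ Schlesinger equations with $n$ singular points \cite{ILT14}, \cite{GL16}.

Bershtein and Shchechkin \cite{BS18} asked what replaces \eqref{eq:GIL} when $c\ne1$. They expected a good answer for the central charges of the $(1,p)$ logarithmic models, partly because of the $SL(2)$ symmetry of these models \cite{F17}. They found it for $c=-2$ and the Painlev\'e III($D_8^{(1)}$) equation. In that case two Fourier series solve a linear system with Painlev\'e coefficients, which they viewed as a Knizhnik--Zamolodchikov equation. Their tool, the Nakajima--Yoshioka blowup relation, connects $c=1$ only with $c=-2$. The Riemann--Hilbert problem behind these series was left open even for $c=-2$.

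We answer the question for all central charges
\begin{equation}\label{eq:c}
c=1-6\frac{(p-p')^2}{N},\qquad N=pp',\quad p,p'\in\Z_{>0}\ \text{coprime},
\end{equation}
and for any number of points $n=g+3$. In a suitable normalization of the momenta, consider the $N^g$ series
\begin{equation}\label{eq:tau}
\tau_j(z)=\sum_{m\in\Z^g}s^m\cZ(\sg+j+Nm|z),\qquad j\in\{0,\dots,N-1\}^g .
\end{equation}
Our main result, Theorem \ref{thm:main}, says that \emph{they form a basis of solutions of a linear system of rank $N^g$, with coefficients rational in a solution of the rank $2$ Schlesinger equations.} Thus one nonlinear equation serves all the central charges \eqref{eq:c}, and $c$ enters only through a linear system over it. For $p'=1$, $n=4$ we obtain moreover
\begin{equation}\label{eq:Wr}
\tau_{\mathrm{VI}}(t)=\mathrm{const}\cdot\big(t(1-t)\big)^{(p^2-1)/6}\,\Wr(\tau_0,\dots,\tau_{p-1}).
\end{equation}
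For $p=1$ this is \eqref{eq:GIL}. For $p=2$ it is the Painlev\'e VI version of the first order bilinear relation of \cite{BS18}.

Fourier series with generic $c$ have been related to quantum Painlev\'e equations \cite{BGM17}; here all the equations are classical. Recent work on the central charges \eqref{eq:c} includes vertex algebras coupled to a connection \cite{FL25} and crossing kernels \cite{RT25}. The latter paper asks whether these kernels play a role in Painlev\'e theory when $c\neq1$.

\paragraph{Method.}
As in \cite{ILT14}, we insert a degenerate field and study its monodromy. For $p,p'>1$ the monodromy matrices of both simplest degenerate fields have noncommuting entries. We use instead a field $\psi$ of dimension $(3p-2)(3p'-2)/4$. It has two null vectors and only two fusion channels, and its braiding matrix is the same as for $c=1$, up to a phase. This field is suggested by the $\mathfrak{sl}_2$ symmetry of the triplet algebras $W_{p,p'}$ \cite{FGST06}, \cite{MS25}, and by the center of the skein algebra at a root of unity \cite{BW16}. We use no results about these algebras.

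A Fourier series $\Psi(y,z)$ with one insertion of $\psi(y)$ then has the form
\begin{equation}\label{eq:RY}
\Psi(y,z)=R(y,z)\,Y(y,z),
\end{equation}
where $Y$ solves a $2\times2$ Fuchsian system and $R$ is rational in $y$. A substitution of this kind appeared in the study of Tracy--Widom laws with even $\beta$ \cite{R13}, \cite{GIKM16}. The null vector equations become an overdetermined system for finitely many coefficients of $R$. A single insertion makes this system holonomic, whatever the number of times is.

It remains to find the rank. We let two points collide and compare the leading terms of a solution on the two components of the limiting curve. This leaves only $N$ possible momenta in the neck, and induction on $n$ gives $N^g$.

\paragraph{Content.}
In Section \ref{sec:setup} we fix notation and state the results. In Section \ref{sec:psi} we construct $\psi$ and compute its braiding. In Section \ref{sec:RH} we formulate and solve the Riemann--Hilbert problem, and deduce Theorem \ref{thm:main}. Convergence of all the series is proven along the way (see \cite{LF26} for estimates at other central charges). Formula \eqref{eq:Wr} is proven in Section \ref{sec:PVI}. Open questions are listed in Section \ref{sec:disc}, and special functions are collected in Appendix \ref{app}.

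\section{Schlesinger equations and $(p,p')$ tau functions}\label{sec:setup}

\subsection{Conformal blocks and their Fourier series}

Since \eqref{eq:c} is symmetric in $p,p'$, we assume that $p'$ is odd. Put
\begin{equation}
\D(\sg)=\frac{\sg^2-(p-p')^2/4}{N},\qquad \nu=2N+1-\frac32(p+p'),\qquad \delta=\frac{N-p+p'}2 .
\end{equation}
Note that $2\nu\in\Z$ and $\delta\in\Z+\frac12$. The Verma module $M(\sg)$ with highest vector $|\sg\ra$ of weight $\D(\sg)$ is irreducible for $2\sg\notin\Z$.

A primary vertex operator of given dimension between two irreducible Verma modules is unique up to a factor. Let $V_\theta(z)\colon M(\sg)\to M(\sg')$ be the operator of dimension $\D(\theta)$ normalized by
\begin{equation}\label{eq:C}
\la\sg'|V_\theta(1)|\sg\ra=C(\sg',\theta,\sg)=
\frac{\prod_{a,b=\pm1}\sG(\theta+a\sg'+b\sg)}{\prod_{b=\pm1}\sG\big(\frac{p'-p}{2}+2b\sg\big)} .
\end{equation}
Here $\sG$ is the inverse double gamma function \eqref{eq:G}. Products of such constants are the usual one-loop factors of Nekrasov functions.

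Take the points $z_0=0$, $z_1,\dots,z_g$, $z_{g+1}=1$, $\infty$ with momenta $\theta_0,\dots,\theta_{g+1},\theta_\infty$. Let $\cT$ be the universal cover of the configuration space of $z=(z_1,\dots,z_g)$, based at $0<z_1<\dots<z_g<1$. The conformal block is
\begin{equation}
\cZ(\sg|z)=\la\theta_\infty|V_{\theta_{g+1}}(z_{g+1})\cdots V_{\theta_1}(z_1)|\theta_0\ra,\qquad \sg=(\sg_1,\dots,\sg_g),
\end{equation}
where $V_{\theta_k}$ maps $M(\sg_{k-1})$ to $M(\sg_k)$, and $\sg_0=\theta_0$, $\sg_{g+1}=\theta_\infty$. It is a monomial times a formal power series in the ratios $z_k/z_{k+1}$.

Throughout the paper the parameters are \emph{generic}, which means that
\begin{equation}\label{eq:generic}
\theta_i,\quad \sg_k,\quad \theta_k\pm\sg_k\pm\sg_{k-1}\ \notin\ \tfrac1{4N}\Z
\end{equation}
for all $i$, all $k=1,\dots,g+1$ and all signs. This condition is preserved by half-integer shifts of the momenta.

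\begin{defn}
For $s\in(\C^*)^g$, the series \eqref{eq:tau} are called $(p,p')$ tau functions.
\end{defn}

For $(p,p')=(2,1)$, $g=1$ they are, up to normalization, the long $c=-2$ tau functions of \cite{BS18}.

\subsection{Monodromy data and equations on tau functions}

\paragraph{Monodromy.}
Rows and columns of $2\times2$ matrices are labelled by $a,b=\pm1$. Put
\begin{equation}\label{eq:B}
B_{ab}(\sg',\theta,\sg)=e^{\pi i(b\sg-a\sg'+N/2)}\,\frac{\cos\pi(a\sg'+b\sg-\theta)}{\cos\pi(2b\sg+N-\delta)} .
\end{equation}
This matrix is $1$-periodic in $\sg$ and in $\sg'$. With $s_{g+1}=1$, let
\begin{equation}
C_k=\diag(s_k^{1/2},s_k^{-1/2})\,B(\sg_k+\tfrac N2,\theta_k,\sg_{k-1}),\qquad
D_k=e^{-2\pi i\nu}\diag(e^{2\pi i\sg_k},e^{-2\pi i\sg_k}).
\end{equation}
Let $\Psi=(\Psi^+,\Psi^-)$ be a multivalued row vector on $\C\setminus\{z_0,\dots,z_{g+1}\}$, with a chosen branch in the upper half-plane. Put $\Psi_{(g+1)}=\Psi$ and $\Psi_{(k-1)}=\Psi_{(k)}C_k$. We say that $\Psi$ \emph{has monodromy} $\rho(\sg,s)$ if, for $k=0,\dots,g+1$, continuation along a circle enclosing exactly $z_0,\dots,z_k$ takes $\Psi_{(k)}$ to $\Psi_{(k)}D_k$. These circles freely generate the fundamental group. The definition extends to all $z\in\cT$ by continuity. Note that $\rho$ depends on $\sg$ only modulo $\Z^g$.

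By \eqref{eq:generic}, the matrix $C_k$ is invertible and has no zero entries. Hence $D_{k-1}$ and $C_k^{-1}D_kC_k$ have no common eigenvector, and $\rho$ is irreducible on each pair of pants. A direct computation gives
\[
\tr D_{k-1}^{-1}C_k^{-1}D_kC_k=(-1)^{p+p'}\,2\cos2\pi\theta_k .
\]
So the monodromy around $z_k$ has eigenvalues $e^{2\pi i(\pm\theta_k-\nu)}$. Irreducible rank $2$ local systems on pants are rigid, and the $s_k$ describe their gluing. Thus $(\sg,s)$ are complex Fenchel--Nielsen coordinates, and a generic $SL(2,\C)$ local system has the form $\rho(\sg,s)$.

\paragraph{Schlesinger equations.}
By Plemelj's theorem \cite{AB94}, $\rho$ is the monodromy of a Fuchsian system. Take any such system, together with its isomonodromic deformation:
\begin{equation}\label{eq:Lax}
\partial_yY=\sum_{i=0}^{g+1}\frac{A_i}{y-z_i}\,Y,\qquad
\partial_{z_k}Y=-\frac{A_k}{y-z_k}\,Y,\qquad Y=(1+O(y^{-1}))\,y^{\Theta}.
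\end{equation}
The matrix $\Theta=\sum A_i$ is constant and diagonal. The residues satisfy the Schlesinger equations $\partial_{z_k}A_i=[A_i,A_k]/(z_i-z_k)$, $i\ne k$. Let $K$ be the field of functions of $z$ generated by $z_1,\dots,z_g$ and the traces of products of the $A_i(z)$. It is closed under differentiation.

For $g=1$ we write $0,t,1$ for the finite points and use them as labels. Then $K=\C(t,\zeta,\zeta',\zeta'')$, where
\begin{equation}\label{eq:zeta}
\zeta=(t-1)\tr A_0A_t+t\tr A_1A_t=t(t-1)\frac{d}{dt}\log\tau_{\mathrm{VI}}
\end{equation}
is the Hamiltonian of Painlev\'e VI.

\begin{thm}\label{thm:main}
Let the parameters be generic and $s\in(\C^*)^g$.

(a) The conformal blocks converge for $|z_1|<\dots<|z_g|<1$ and continue holomorphically to $\cT$. The series $\tau_j$ converge locally uniformly on $\cT$.

(b) The $N^g$ functions $\tau_j$ are linearly independent over $\C$. The vector $(\tau_j)_j$ and all its partial derivatives span a space of dimension exactly $N^g$ over $K$.
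\end{thm}

Choose $N^g$ derivatives which form a basis of this space. They are the rows of a matrix $\mathsf T$. Part (b) says that $\mathsf T$ is a fundamental matrix of a system
\begin{equation}\label{eq:KZ}
\partial_{z_k}\mathsf T=\mathsf H_k\mathsf T,\qquad \mathsf H_k\in\mathrm{Mat}_{N^g}(K).
\end{equation}
For $g=1$, the functions $\tau_0,\dots,\tau_{N-1}$ form a basis of solutions of a scalar equation of order $pp'$ with coefficients in $\C(t,\zeta,\zeta',\zeta'')$. The system \eqref{eq:KZ} is obtained by linear algebra from the explicit equations of Section \ref{ssec:KZ}. The parameters $\sg,s$ enter those equations only through the $A_i$.

\begin{thm}\label{thm:Wr}
Let $p'=1$ and $g=1$, so that $\nu=(p-1)/2$. Let $Y_0$ solve \eqref{eq:Lax}, where $A_0,A_t,A_1$ have eigenvalues $\pm\theta_0,\pm\theta_t,\pm\theta_1$ and $\Theta=\diag(\theta_\infty,-\theta_\infty)$. Suppose that $(y(y-t)(y-1))^{-\nu}Y_0$ has monodromy $\rho(\sg,s)$ with generic parameters. Then the tau function \eqref{eq:zeta} of $Y_0$ is given by \eqref{eq:Wr}, with a nonzero constant.
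\end{thm}

\section{Degenerate field with classical monodromy}\label{sec:psi}

\subsection{Definition of the field $\psi$}

Consider a matrix element with a field of dimension $\D$ at $y$, and with primaries of dimensions $\D_i$ at $z_i$ and $\D_\infty$ at infinity. As a function of $y$ and all the $z_i$, it is translation invariant and homogeneous of degree $\D_\infty-\D-\sum\D_i$. The action of $L_{-k}$, $k\geq1$, on the field at $y$ is given by
\begin{equation}\label{eq:L}
\cL_{-k}=\sum_i\Big(\frac{(k-1)\D_i}{(z_i-y)^k}-\frac{1}{(z_i-y)^{k-1}}\,\partial_{z_i}\Big).
\end{equation}

Put $\D_{r,r'}=\D(\frac{rp-r'p'}2)$ and $I_r=\{-r+1,-r+3,\dots,r-1\}$. The Verma module of weight $\D_{r,r'}$ has a singular vector, given by an operator $S_{r,r'}=L_{-1}^{rr'}+\dots$ of level $rr'$. We use two standard facts about it.

The first is the Feigin--Fuchs projection formula \cite{FF90}. If \eqref{eq:L} has a single point $z_0$, of dimension $\D(\sg)$, then for all $e,\sg$
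\begin{equation}\label{eq:FF}
S_{r,r'}(\cL)\,(y-z_0)^e=(y-z_0)^{e-rr'}\!\!\prod_{k\in I_r,\ l\in I_{r'}}\!\!\Big(e+\D(\sg)+\D_{r,r'}-\D\big(\sg+\tfrac{kp+lp'}2\big)\Big).
\end{equation}
The descendant of a vertex operator by a singular vector is again primary, and \eqref{eq:FF} tells when it vanishes.

The second is the Benoit--Saint-Aubin formula \cite{BSA88}. It writes $S_{r,1}$ as a sum of the products $L_{-k_1}\cdots L_{-k_m}$ over all compositions of $r$, each with a nonzero coefficient.

Let $4\sg\notin\Z$. Consider the vertex operators of dimension $\D_{p'+1,1}$ from $M(\sg)$ to $M(\sg+kp/2)$, where $k\in I_{p'+1}$. By \eqref{eq:FF} they are annihilated by $S_{p'+1,1}$. We denote by $\chi^\pm$ the two \emph{extreme} ones, $k=\pm p'$, and normalize them by
\begin{equation}\label{eq:chi}
\la\sg+bN/2|\chi^b(1)|\sg\ra=\gamma(2b\sg+N-\delta),
\end{equation}
where $\gamma$ is defined in \eqref{eq:gamma}. Since $\D_{p'+1,1}=\D_{p'-1,2p-1}$, there is a second singular vector.

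\begin{defn}
Let $\psi^\pm=S_{p'-1,2p-1}\chi^\pm$ for $p'>1$, and $\psi^\pm=\chi^\pm$ for $p'=1$.
\end{defn}

The operators $\psi^\pm\colon M(\sg)\to M(\sg\pm N/2)$ are primary of dimension
\[
h=\tfrac14(3p-2)(3p'-2)=\D_{3p'-1,1}=\D_{1,3p-1}=\nu+\tfrac N4 .
\]
Formula \eqref{eq:FF} has the following consequences.
\begin{itemize}
\item $S_{p'-1,2p-1}$ annihilates the non-extreme operators, because of the factors with $l=0$.
\item $\psi^\pm\ne0$. Indeed, $kp+lp'=\pm N$ implies $p'\mid k$, which is impossible for $k\in I_{p'-1}$.
\item $\psi^\pm$ is annihilated by $S_{3p'-1,1}$ and by $S_{1,3p-1}$.
\end{itemize}
So matrix elements with an insertion of $\psi^\pm(y)$ are annihilated by the two operators
\begin{equation}\label{eq:null}
\cN=S_{3p'-1,1}(\cL),\qquad \cN'=S_{1,3p-1}(\cL).
\end{equation}

\subsection{Braiding}

\begin{prop}\label{prop:braid}
Let $4\sg,4\sg'\notin\Z$. Between $M(\sg)$ and $M(\sg')$, the matrix elements of $V_\theta(1)\psi^b(y)$ converge for $0<|y|<1$, and those of $\psi^a(y)V_\theta(1)$ converge for $|y|>1$. They have regular singularities at $0,1,\infty$. After continuation through the upper half-plane,
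\begin{equation}\label{eq:braid}
V_\theta(1)\psi^b(y)=\sum_{a=\pm1}\psi^a(y)V_\theta(1)\,B_{ab}(\sg',\theta,\sg).
\end{equation}
\end{prop}

\begin{proof}
By the Ward identities it is enough to treat highest vectors. The singular vector $S_{p'+1,1}$ gives a Fuchsian equation of order $p'+1$. The $p'+1$ channels give a basis of its solutions near $0$, and another basis near $\infty$. We show that $B_{ab}$ is the coefficient of $\chi^aV_\theta$ in the continuation of $V_\theta\chi^b$. Then \eqref{eq:braid} follows by applying $S_{p'-1,2p-1}(\cL)$, which removes the non-extreme channels. By the symmetries $\sg\mapsto-\sg$ and $\sg'\mapsto-\sg'$, we may take $a=b=1$.

First normalize all the operators by $1$, and use powers of $-y$ on the negative axis. Denote the resulting coefficient by $\mathcal K$. It is holomorphic for $2\sg,2\sg'\notin\Z$. Put $m=p'$ and $\kappa=p/p'$.

Identify irreducible Verma modules with Fock modules. Then the operator $\phi\colon M(\sg)\to M(\sg+p/2)$ of dimension $\D_{2,1}$ is an exponential of the free field, and $\chi^+$ is its $m$-th normally ordered power. Hence
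\begin{multline*}
\la\sg'|V_\theta(1)\phi(y_1)\cdots\phi(y_m)|\sg\ra\\
=\prod_{i<j}(y_i-y_j)^{\kappa/2}\prod_iy_i^{\frac{\sg}{p'}+\frac{1-\kappa}2}(1-y_i)^{\frac{\theta}{p'}+\frac{1-\kappa}2}\,F(y_1,\dots,y_m),
\end{multline*}
where $F$ is a symmetric power series with $F(0)=1$. The matrix element of $V_\theta\chi^+$ is obtained by dropping the first product and setting all $y_i=y$.

The null vector $L_{-1}^2-\kappa L_{-2}$ of the fields $\phi$ gives the system \eqref{eq:Kaneko} for $F$, with
\[
\sa,\sfb=\frac12+\frac{(m-1)\kappa}2+\frac{\sg+\theta\pm\sg'}{p'},\qquad \sfc=1+(m-1)\kappa+\frac{2\sg}{p'} .
\]
So $F$ is the hypergeometric function of Appendix \ref{app}. Take real parameters with $\sg\gg\sg'\gg1$ and $\theta$ bounded. Then the channel $\chi^+V_\theta$ dominates the others as $y\to-\infty$, and $\mathcal K$ is the limit \eqref{eq:limit}. By \eqref{eq:gamma},
\begin{equation}\label{eq:K}
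\mathcal K=\frac{\gamma(2\sg+\delta)\,\gamma(2\sg'-\delta)}{\gamma(\sg+\sg'+\theta)\,\gamma(\sg+\sg'-\theta)} .
\end{equation}
By analyticity this holds for all parameters.

The normalizations \eqref{eq:C} and \eqref{eq:chi} multiply $\mathcal K$ by
\[
\frac{C(\sg',\theta,\sg+\frac N2)}{C(\sg'-\frac N2,\theta,\sg)}=\frac{\gamma(\theta+\sg+\sg')}{\gamma(\theta-\sg-\sg')}\,\frac{\gamma(\delta-N-2\sg)}{\gamma(2\sg+\delta)}
\qquad\text{and}\qquad
\frac{\gamma(2\sg+N-\delta)}{\gamma(2\sg'-\delta)} .
\]
Returning from powers of $-y$ to powers of $y$ gives the factor $e^{\pi i(\sg-\sg'+N/2)}$. By the reflection formula \eqref{eq:refl}, the product is $B_{++}$.
\end{proof}

\section{Riemann--Hilbert problem}\label{sec:RH}

\subsection{Statement of the problem}

\begin{defn}\label{def:RH}
A solution of the Riemann--Hilbert problem is a row $\Psi(y,z)$, holomorphic for $z$ in a domain of $\cT$ and multivalued holomorphic for $y\ne z_i$, such that:
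\begin{itemize}
\item[(i)] $\Psi$ has monodromy $\rho(\sg,s)$;
\item[(ii)] $\Psi$ has at most power growth at $y=z_i$ and $y=\infty$, locally uniformly in $z$;
\item[(iii)] $\cN\Psi=\cN'\Psi=0$, with dimensions $\D(\theta_i)$ at $z_i$ and $\D(\theta_\infty+N/2)$ at infinity.
\end{itemize}
\end{defn}

In (iii), $\Psi$ is extended to arbitrary $z_0,z_{g+1}$ by translation invariance and homogeneity.

\begin{thm}\label{thm:RH}
The space of solutions has dimension $N^g$. It has a basis $\Psi_j$ such that $\Psi_j^+=y^{\theta_\infty-\nu}\big(\tau_j(z)+O(y^{-1})\big)$ as $y\to\infty$.
\end{thm}

We start with the local exponents. They need not be prescribed, since they follow from (iii).

\begin{lemma}\label{lem:exp}
Let $f$ be annihilated by $\cN$ and $\cN'$ with arbitrary dimensions $\D_i,\D_\infty$. Let $e\notin\frac1{4N}\Z$ and $f_0\not\equiv0$.

(a) If $f=(y-z_i)^e(f_0(z)+O(y-z_i))$, then $\D_i=\D(e+\nu)$. Moreover, the indicial polynomial of $\cN$ has nonzero $\D_i$-derivative at $(e,\D_i)$.

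(b) If $f=y^e(f_0(z)+O(y^{-1}))$, then $\D_\infty=\D(e+\nu+N/2)$.
\end{lemma}

\begin{proof}
(a) Write $\D_i=\D(\sg)$. The most singular terms come from the $i$-th summand of \eqref{eq:L}, so the two indicial polynomials are given by \eqref{eq:FF}. Therefore
\[
N(e+h)=kp\,\sg+\tfrac14(kp)^2=lp'\sg+\tfrac14(lp')^2
\]
for some $k\in I_{3p'-1}$ and $l\in I_{3p-1}$. The assumption on $e$ gives $4\sg\notin\Z$, and hence $kp=lp'$. Since $k$ is odd and $|k|<3p'$, we get $k=\pm p'$, that is, $e=\pm\sg-\nu$. Only one factor of the indicial polynomial of $\cN$ vanishes. It is linear and nonconstant in $\sg$, and $\sg\neq0$. This gives the second claim.

(b) Expand \eqref{eq:L} in $y^{-1}$, using translation invariance and homogeneity. The leading part is the operator for a single finite point of dimension $\D_\infty-h-e$. Up to sign, the product in \eqref{eq:FF} is symmetric in the dimensions at $z_0$ and at infinity. So the argument of (a) applies.
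\end{proof}

Let $\Psi\neq0$ be a solution. Since $\rho$ is irreducible, no nontrivial constant combination of $\Psi^+,\Psi^-$ vanishes. In an eigenbasis of the local monodromy, the components of $\Psi$ therefore have the leading exponents
\begin{equation}\label{eq:exponents}
\pm\theta_i-\nu\ \text{ at }y=z_i,\qquad\quad \theta_\infty-\nu,\ \ -\theta_\infty-N-\nu\ \text{ at }y=\infty .
\end{equation}

\subsection{Knizhnik--Zamolodchikov equations}\label{ssec:KZ}

A \emph{frame} is a matrix $Y(y,z)$, invertible for $y\ne z_i$, whose rows satisfy (i), (ii) and whose inverse satisfies (ii). Frames exist near every point of $\cT$, and can be chosen locally holomorphic in $s$. Indeed, Plemelj's theorem gives a Fuchsian one at a given $(z,s)$, and Birkhoff factorization persists holomorphically under small perturbations.

Fix a frame. Put $\Pi(y)=\prod_{i=0}^{g+1}(y-z_i)$ and $\vartheta_k=z_k\partial_{z_k}$. For large $L$ the matrices
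\begin{equation}\label{eq:conn}
\Pi^L\,\partial_yY\,Y^{-1},\qquad \Pi^L\,\vartheta_kY\,Y^{-1}
\end{equation}
are polynomials in $y$. By \eqref{eq:exponents}, for large $L,L'$ every solution has the form
\begin{equation}\label{eq:P}
\Psi=\Pi(y)^{-L}P(y,z)\,Y(y,z),
\end{equation}
where $P$ is a row of polynomials in $y$ of degree at most $L'$. Conversely, any such row satisfies (i) and (ii).

Let $\mathbf r(z)\in\C^d$ be the vector of coefficients of $P$. The expressions $(\cN\Psi)Y^{-1}$ and $(\cN'\Psi)Y^{-1}$ are rational in $y$. Multiply them by a power of $\Pi$ and equate all coefficients to zero. We get a finite linear system of differential equations on $\mathbf r$, which we denote by $\cE$. It is equivalent to the Riemann--Hilbert problem. Its coefficients lie in the ring $\mathcal R$ generated by the $z_k$, the coefficients of \eqref{eq:conn}, and their $\vartheta$-derivatives.

\begin{lemma}\label{lem:finite}
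Let $z^0$ be a configuration in which all points are distinct, except that $z_1=0$ is allowed. There is an integer $M$ such that $\cE$ implies
\begin{equation}\label{eq:Pfaff}
\vartheta_k\mathbf f=\Omega_k\mathbf f,\quad k=1,\dots,g,\qquad\text{where }\ \mathbf f=(\vartheta^\alpha\mathbf r)_{|\alpha|<M}.
\end{equation}
The entries of $\Omega_k$ are elements of $\mathcal R$ divided by a polynomial in $z$ which does not vanish at $z^0$.
\end{lemma}

\begin{proof}
Eliminate $\partial_{z_0}$ and $\partial_{z_{g+1}}$ from \eqref{eq:L}. Then $\cL_{-1}=\partial_y$. The other $\cL_{-k}$ become first order operators in $\partial_y,\vartheta_1,\dots,\vartheta_g$ with coefficients in $\C[y,z,\Pi^{-1}]$. The symbol of $\cL_{-2}$ with respect to the $\vartheta_k$ is
\[
T_\xi(y)=\frac1{y(y-1)}\sum_{k=1}^g\frac{(z_k-1)\,\xi_k}{y-z_k} .
\]
At $z^0$ this rational function is nonzero for every $\xi\in\C^g\setminus0$.

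The level of $\cN$ is even: $3p'-1=2\ell$. Among the compositions of $2\ell$, only $(2,\dots,2)$ has $\ell$ parts greater than $1$. So the equations coming from $\cN$ have order $\ell$. Up to a nonzero scalar factor, their symbol is the map $P\mapsto T_\xi^\ell P$. It is injective for $\xi\ne0$.

Hence the quotient of $\C[\xi]^d$ by the rows of the symbol is a graded module supported at $\xi=0$. By the Nullstellensatz it vanishes in some degree $M\geq\ell$. Differentiate the equations $M-\ell$ times. We obtain a linear system for the derivatives of order $M$, whose matrix is polynomial in $z$ and has full column rank at $z^0$. Solving it gives \eqref{eq:Pfaff}.
\end{proof}

Along any segment, \eqref{eq:Pfaff} is a linear ordinary differential equation. So every local solution continues to the whole of $\cT$, and holomorphic dependence on $s$ is preserved. The continuation satisfies $\cE$ by the identity theorem.

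\subsection{Collision of two points}\label{ssec:glue}

We prove Theorem \ref{thm:RH} by induction on $g$, letting $t=z_1$ tend to $0$ along the positive axis. The sphere splits into two components. The \emph{outer} one has the points $0,z_2,\dots,z_{g+1},\infty$ and monodromy given by $C_2,\dots,C_{g+1}$. The \emph{inner} one has the coordinate $w=y/t$ and the points $0,1,\infty$. Unless stated otherwise, in Sections \ref{ssec:glue}--\ref{ssec:upper} rows and frames are written in the basis of $\Psi_{(1)}$.

Choose $\Lambda=\diag(\Lambda_+,\Lambda_-)$ with $\Lambda_\pm\in\pm\sg_1-\nu+\Z$, such that $\lambda=\Lambda_+-\Lambda_-$ satisfies $|\re\lambda|<1$. Put
\[
x=s_1t^\lambda,\qquad u=(t,\ tx,\ t/x).
\]
Then $u\to0$ as $t\to0$. Let $\mathcal O$ be the ring of holomorphic functions of $z'=(z_2,\dots,z_g)$ and $s_2,\dots,s_g$ near an arbitrary given point. Let $\widehat{\cA}\subset\mathcal O[x^{\pm1}][[t]]$ be the ring of formal power series in $u$, and $\cA$ the subring of convergent ones. Both are preserved by $\vartheta_1=t\partial_t+\lambda x\partial_x$.

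Choose a frame $Y'$ of the outer problem, and a frame $Y''(w)$ of the three-point problem with momenta $\theta_0,\theta_1,\sg_1$, such that
\[
Y'=G'(y)\,y^\Lambda\ \text{ near }y=0,\qquad Y''=G''(1/w)\,w^\Lambda\ \text{ near }w=\infty .
\]
Here $G',G''$ are holomorphic and $G'(0)=G''(0)=1$. Fuchsian frames have this form with some exponents. Multiplying on the left by $\diag(y^{\pm1},1)$ or $\diag(1,y^{\pm1})$, and renormalizing, shifts one exponent by $\pm1$. So we can reach $\Lambda$.

With $\mathsf s=\diag(s_1^{1/2},s_1^{-1/2})$, the matrix
\[
\widetilde Y=t^\Lambda\,\mathsf s\,Y''(y/t)\,\mathsf s^{-1}=\widetilde G\,y^\Lambda
\]
has the required monodromy around $0$ and $t$. The matrix $\widetilde G$ is obtained from $G''(t/y)$ by multiplying the off-diagonal entries by $x^{\pm1}$.

The next lemma is a form of the gluing construction of \cite{J82}, \cite{GL16}.

\begin{lemma}\label{lem:glue}
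For small $\epsilon$ and $u$ there is a frame $Y$ equal to $F_{\rm out}Y'$ for $|y|\ge\epsilon$ and to $F_{\rm in}\widetilde Y$ for $|y|\le\epsilon$. The matrices $F_{\rm out},F_{\rm in}$ are holomorphic and invertible in these regions, and holomorphic in $u$. We have $F_{\rm out}=1+\sum_{k\geq1}t^kF_k$, where $F_k$ is a Laurent polynomial in $x$ and a polynomial in $y^{-1}$ of degree at most $k$. For this frame, the coefficients of $\cE$ and of \eqref{eq:Pfaff} lie in $\cA$.
\end{lemma}

\begin{proof}
On $|y|=\epsilon$ the matrix $\widetilde G$ is holomorphic in $u$ and equals $1$ at $u=0$. So the Birkhoff problem
\[
F_{\rm out}G'=F_{\rm in}\widetilde G,\qquad F_{\rm out}(\infty)=1,
\]
has a solution holomorphic in $u$. The coefficient of $t^k$ in $F_{\rm in}\widetilde GG'^{-1}$ is meromorphic in the disc, with only a pole of order at most $k$ at $0$. This proves the claim on $F_k$.

The orders of growth of $Y$ at the singular points do not depend on $t,s_1$. So $L$, $L'$ and the degrees of \eqref{eq:conn} can be bounded uniformly. The coefficients of \eqref{eq:conn} can be computed from $F_{\rm out}Y'$, and hence lie in $\cA$. It remains to apply Lemma \ref{lem:finite} at $z_1=0$.
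\end{proof}

Since $s_1$ is arbitrary, all these identities hold with $t$ and $x$ as independent variables.

\subsection{Fourier series solve the problem}

Write $V_i=V_{\theta_i}(z_i)$. For $k=0,\dots,g+1$ introduce the formal series
\begin{equation}\label{eq:Psihat}
\widehat\Psi^a_{(k)}=\sum_ms^m\,\la\theta_\infty+\tfrac N2|V_{g+1}\cdots V_{k+1}\,\psi^a(y)\,V_k\cdots V_1|\theta_0\ra .
\end{equation}
For $i=1,\dots,g$ the operator $V_i$ takes values in $M(\sg_i+Nm_i)$, where $m_i\in\Z$ for $i\le k$ and $m_i\in\Z+\frac12$ for $i>k$. Formally, \eqref{eq:braid} and the periodicity of $B$ give $\widehat\Psi_{(k-1)}=\widehat\Psi_{(k)}C_k$. This is the origin of the definition of $\rho$.

\begin{prop}\label{prop:exist}
Theorem \ref{thm:main}(a) holds. There is a solution $\Psi$, holomorphic in $s$, such that $\widehat\Psi_{(g+1)}$ is the expansion of $\Psi_{(g+1)}$ at $y=\infty$ and $\widehat\Psi_{(0)}$ is the expansion of $\Psi_{(0)}$ at $y=0$.
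\end{prop}

\begin{proof}
For $g=0$ this is Proposition \ref{prop:braid}. Assume the statement for $g-1$.

\emph{Step 1: the series in the neck.} In $\widehat\Psi_{(1)}$, perform all summations related to the outer component. They converge by the induction hypothesis, because descendants at $0$ are produced by differential operators independent of $m_2,\dots,m_g$.

Put $\mu=\D(\sg_1)-\D(\theta_0)-\D(\theta_1)$. The summand of $\widehat\Psi^a_{(1)}$ with $m_1=m$ has the form
\begin{equation}\label{eq:Gauss}
t^\mu y^{\Lambda_a}\,x^m\,(t/y)^{Nm^2+O(|m|+1)}\,y^{Nm^2+O(|m|+1)}\cdot\big(\text{power series in }y,\ t/y\big),
\end{equation}
where the exponents of the last two monomials are integers. So $t^{-\mu}\widehat\Psi_{(1)}y^{-\Lambda}$ has entries in the ring
\[
\mathcal B=\mathcal O[x^{\pm1}][[y,t/y]][t^{-1}].
\]
By Lemma \ref{lem:glue}, $Yy^{-\Lambda}\in GL_2(\mathcal B)$. Thus the row $P=\Pi^L\,\widehat\Psi_{(1)}Y^{-1}$ is well defined, with entries in $t^\mu\mathcal B$.

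\emph{Step 2: $P$ is a polynomial in $y$.} We view $P$ as a series in $y$ and $t$, and compute it in two ways.

First insert a basis $\{v\}$ of $M(\sg_1+Nm)$ between $\psi$ and $V_1$:
\begin{equation}\label{eq:outer}
\widehat\Psi_{(1)}=\sum_{m,v}s_1^m\,\Psi'_v(y,z')\,\la v^*|V_1|\theta_0\ra .
\end{equation}
For the highest vector $v$, the row $\Psi'_v$ is by induction a solution of the outer problem. Its monodromy does not depend on $m$. For other $v$, it is obtained from this solution by the first order Ward operators of $L_{-k}$. These have rational coefficients and are tangent to the divisors $y=z_i$, $i\ge2$, and $y=\infty$. Hence $\Psi'_vY'^{-1}$ is rational, and the orders of its poles outside $y=0$ are bounded independently of $m,v$. The series $F_{\rm out}^{-1}$ contains no positive powers of $y$. So for large $L$, the powers of $y$ in $P$ are bounded above.

Now insert a basis $\{v\}$ of $M(\sg_1+Nm'')$, $m''\in\Z+\frac12$, to the left of $\psi$. Each term is a $y$-independent multiple of the row
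\begin{equation}\label{eq:inner}
\big(\la v^*|\psi^+(y)V_1|\theta_0\ra,\ \la v^*|\psi^-(y)V_1|\theta_0\ra\big)\,\mathsf s^{-1}.
\end{equation}
By Proposition \ref{prop:braid} this row has the monodromy of $\widetilde Y$. The Ward operators of $L_k$ are tangent to $w=0$ and $w=1$. So for large $L$, independent of $m''$ and $v$, the product of \eqref{eq:inner} with $(y(y-t))^L\widetilde Y^{-1}$ is a polynomial in $y$. The series $F_{\rm in}^{-1}$ contains no negative powers of $y$. Hence neither does $P$.

\emph{Step 3: convergence.} The series $\widehat\Psi_{(1)}$ is annihilated by $\cN$ and $\cN'$. So the coefficients of $P$ solve $\cE$ formally, and therefore solve \eqref{eq:Pfaff}. By \eqref{eq:Gauss} and \eqref{eq:outer} they lie in $t^{\mu'}\widehat\cA$ for some $\mu'$.

Write $\mathbf f=t^{\mu'}\sum_{|m|\le k}\mathbf f_{k,m}t^kx^m$ and $\Omega_1=\sum_{|m|\le k}\Omega_{k,m}t^kx^m$. Then
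\begin{equation}\label{eq:Frob}
(\mu'+k+\lambda m-\Omega_{0,0})\,\mathbf f_{k,m}=\sum_{k'\ge1,\ m'}\Omega_{k',m'}\,\mathbf f_{k-k',m-m'},
\end{equation}
and $|k+\lambda m|\ge(1-|\re\lambda|)k$. Let $\|\cdot\|_k$ be the sum over $m$ of the sup norms of the coefficients of $t^kx^m$. For large $k$ we get
\[
\|\mathbf f\|_k\le\sum_{k'\ge1}\|\Omega_1\|_{k'}\|\mathbf f\|_{k-k'} .
\]
So $\|\mathbf f\|_k$ grows at most geometrically, and $P$ converges for small $u$.

Formula \eqref{eq:P} now defines a solution $\Psi$, which continues to $\cT$. Its expansion in $t$ at fixed $y$ is \eqref{eq:outer}. By induction, the expansion of $\Psi_{(g+1)}$ at infinity is therefore $\widehat\Psi_{(g+1)}$. Its expansion in $t$ at fixed $w$ is the sum of the terms \eqref{eq:inner}. By \eqref{eq:braid}, the expansion of $\Psi_{(0)}$ at $0$ is $\widehat\Psi_{(0)}$.

\emph{Step 4: individual blocks.} The leading coefficient of $\widehat\Psi^+_{(g+1)}$ is a nonzero constant times $\tau_0$. So $\tau_0$, summed as a series in $u$, extends to a holomorphic function on $\cT\times(\C^*)^g$. Its Laurent series in $s$ converges locally uniformly there.

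For small $t$ the coefficient of $s^m$ is $\cZ(\sg+Nm|z)$, which therefore continues to $\cT$. Divided by its leading monomial, this function is single-valued on $0<|z_k/z_{k+1}|<1$, as one sees for small $t$. Its Laurent series there is the formal conformal block, which thus converges. Replacing $\sg$ by $\sg+j$ gives the statement for $\tau_j$.
\end{proof}

Since $\rho(\sg+j,s)=\rho(\sg,s)$, we obtain $N^g$ solutions $\Psi_j$ of the same problem.

They are linearly independent, because the $\tau_j$ are. To see this, order complex numbers by real part and then by imaginary part. The numbers $\D(\sg_1+k)$, $k\in\Z$, are distinct. So the smallest exponent of $t$ in $\tau_j$ determines $j_1$. The corresponding coefficient is a nonzero multiple of the outer tau function with index $(j_2,\dots,j_g)$. These are independent by induction.

\subsection{There are no other solutions}\label{ssec:upper}

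\begin{prop}\label{prop:upper}
The space of solutions has dimension at most $N^g$.
\end{prop}

\begin{proof}
For $g=0$, by \eqref{eq:exponents} a solution is determined by the leading coefficient of $\Psi^+$ at infinity. Let $g\ge1$, fix $s$, and let $\Psi\ne0$ be a solution. Put $\D_0=\D(\theta_0)$ and $\D_1=\D(\theta_1)$.

\emph{Step 1: expansions.} Use the frame of Lemma \ref{lem:glue}, and solve $\vartheta_1\mathbf f=\Omega_1\mathbf f$ at one value of $z'$ by the Frobenius method. The recursion \eqref{eq:Frob} has only finitely many resonances, so the estimate above applies. Hence every solution is a convergent series in the monomials $t^\mu\log^kt$. Here $k$ is bounded, and $\mu$ lies in finitely many translates of the monoid generated by $1$ and $1\pm\lambda$.

The other equations \eqref{eq:Pfaff} transport $\mathbf f$ in $z'$ by a matrix with entries in $\cA$. So the coefficients of the series are holomorphic in $z'$.

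By \eqref{eq:P}, $\Psi$ has an expansion of the same kind at fixed $y$. Its coefficients are rational rows times $Y'$. It also has one at fixed $w$, with coefficients that are rational rows times $Y''\mathsf s^{-1}$. Both are rearrangements of the expansion of $\Psi$ in the annulus $|t|<|y|\le\epsilon$ in the monomials $t^\mu y^e\log^kt$. To each such monomial assign the pair
\[
(\alpha,\beta)=(\mu+\D_0+\D_1,\ \ \mu+e+h+\D_0+\D_1).
\]
In a conformal block, $\alpha$ and $\beta$ would be the $L_0$-eigenvalues on the two sides of $\psi$. The \emph{leading term} of an expansion is the one with the smallest exponent of $t$, and then with the largest power of $\log t$.

\emph{Step 2: the outer leading term.} Let $t^\mu\log^kt\cdot\Phi(y,z')$ be the leading term at fixed $y$. It has the smallest $\alpha$. Restore $z_0$ and put $z_1=z_0+t$. Up to $O(t)$, the terms $i=0,1$ of \eqref{eq:L} combine into the term of one point $z_0$ with dimension $\D_0+\D_1+t\partial_t$. So $\Phi$ solves the outer problem with dimension $\alpha$ at $0$. Denote the operators of that problem by $\cN_\alpha,\cN'_\alpha$.

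The outer monodromy is irreducible, so both components of $\Phi$ are nonzero. By Lemma \ref{lem:exp}(a), $\alpha=\D(\sg')$ for some $\sg'\in\sg_1+\Z$, and $\Phi^\pm$ has the leading exponent $\pm\sg'-\nu$ at $0$. Therefore both pairs
\begin{equation}\label{eq:pair1}
\big(\D(\sg'),\ \D(\sg'\pm N/2)\big)
\end{equation}
occur in $\Psi$.

We claim that $k=0$. Otherwise the coefficient $\Phi_1$ of $t^\mu\log^{k-1}t$ satisfies
\[
\cN_\alpha\Phi_1+k\,(\partial_\alpha\cN_\alpha)\Phi=0,
\]
and similarly for $\cN'_\alpha$. Suppose that the leading exponent of $\Phi_1^+$ at $0$ is smaller than $\sg'-\nu$. Then it is a common root of the two indicial polynomials, which is impossible by the proof of Lemma \ref{lem:exp}(a). So it is not smaller. The lowest term of the equation then says that the $\alpha$-derivative of the indicial polynomial vanishes at $\sg'-\nu$. This contradicts Lemma \ref{lem:exp}(a).

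\emph{Step 3: the inner leading term.} The leading term at fixed $w$ has the smallest $\beta$. In the variable $w$, the terms $i=0,1$ of $\cL_{-k}$ have order $t^{-k}$, and the other terms have order $1$. So the leading coefficient solves the three-point equations with dimension $\beta$ at infinity. Again both its components are nonzero. By Lemma \ref{lem:exp}(b), $\beta=\D(\sg'')$ for some $\sg''\in\sg_1+N/2+\Z$, and both pairs
\begin{equation}\label{eq:pair2}
\big(\D(\sg''\pm N/2),\ \D(\sg'')\big)
\end{equation}
occur in $\Psi$.

\emph{Step 4: counting.} The minimality of $\alpha$ in \eqref{eq:pair1} and of $\beta$ in \eqref{eq:pair2} gives, for both signs,
\begin{equation}\label{eq:ineq}
\D(\sg')\le\D(\sg''\pm N/2),\qquad \D(\sg'')\le\D(\sg'\pm N/2).
\end{equation}
The numbers $\sg',\sg''$ have the same imaginary part. For $a=|\re\sg'|$ and $b=|\re\sg''|$ we obtain
\[
a^2\le(b-N/2)^2,\qquad b^2\le(a-N/2)^2 .
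\]
Adding these inequalities gives $a+b\le N/2$.

Thus $|\re\sg'|\le N/2$. If equality holds, then $\re\sg''=0$, and the two boundary values are $\sg''\pm N/2$. The first inequality of \eqref{eq:ineq} allows only one of them. So $\sg'$ belongs to a fixed set of $N$ elements of $\sg_1+\Z$.

Filter the space of solutions by the outer leading exponent. There are at most $N$ nonzero graded pieces. Since $k=0$, each of them embeds into the space of solutions of the outer problem with $\theta_0$ replaced by $\sg'$. That space has dimension at most $N^{g-1}$.
\end{proof}

Propositions \ref{prop:exist} and \ref{prop:upper} prove Theorem \ref{thm:RH}.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
We use the frame \eqref{eq:Lax}, with a change of gauge. The projectors onto the eigenspaces of $\Theta$ are linear in $\sum A_i$, with constant coefficients. So the diagonal entries of the $A_i$ and the products $(A_i)_{+-}(A_k)_{-+}$ belong to $K$.

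By irreducibility, some entry $\varkappa=(A_i)_{+-}$ and some entry $(A_k)_{-+}$ are nonzero. Replace $Y$ by $\diag(1,\varkappa)Y$. Then all entries of the new residues lie in $K$. By the Schlesinger equations, so do the derivatives of $\log\varkappa$. Hence $\cE$ has coefficients in $K$.

Let $\mathcal M$ be the $K[\partial_{z_1},\dots,\partial_{z_g}]$-module generated by the components of $\mathbf r$, with relations $\cE$. By Lemma \ref{lem:finite} it has finite dimension over $K$. This dimension equals the dimension of the space of holomorphic solutions near a generic point. By Theorem \ref{thm:RH} it is $N^g$.

The coefficients of the expansion of the first column of $Y$ at infinity lie in $K$. So the coefficient of $y^{\theta_\infty-\nu}$ in $\Psi^+$ is a $K$-linear form in $\mathbf r$, that is, an element of $\mathcal M$. Its value on $\Psi_j$ is $\tau_j$. Therefore the derivatives of $(\tau_j)_j$ span a space of dimension at most $N^g$ over $K$. The $\tau_j$ are linearly independent over $\C$, so by the Wronskian criterion the dimension is at least $N^g$.
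\end{proof}

\section{Painlev\'e VI tau function from $(p,1)$ tau functions}\label{sec:PVI}

Let $p'=1$ and $g=1$. Put $\D_i=\D(\theta_i)$ for $i=0,t,1$, and
\[
\D_*=\D(\theta_\infty+p/2)-h-\D_0-\D_t-\D_1 .
\]
The equation $\cN\Psi=0$ has second order:
\begin{multline}\label{eq:BPZ}
\frac{t(t-1)}{y(y-1)(y-t)}\,\partial_t\Psi=\frac1p\,\partial_y^2\Psi+\Big(\frac1y+\frac1{y-1}\Big)\partial_y\Psi\\
-\Big(\frac{\D_0}{y^2}+\frac{\D_t}{(y-t)^2}+\frac{\D_1}{(y-1)^2}+\frac{\D_*}{y(y-1)}\Big)\Psi .
\end{multline}
Substitute $\Psi^+=y^{\theta_\infty-\nu}\sum_{k\geq0}f_k(t)y^{-k}$, where $f_0=\tau$. We get
\begin{equation}\label{eq:rec}
t(t-1)f_k'=U_{k+1}f_{k+1}+J_kf_k+\dots,
\end{equation}
where the dots stand for a combination of $f_0,\dots,f_{k-1}$ with coefficients polynomial in $t$, and
\[
U_k=\frac{k(k-2\theta_\infty-p)}p,\qquad J_k=-(1+t)U_k+\theta_\infty-\nu-k-2t\D_t-2\D_1-\D_* .
\]
Thus $f_k=\mathcal D_k\tau$ for a differential operator $\mathcal D_k$ of order $k$. Its leading coefficient is $(t(t-1))^k/(U_1\cdots U_k)$.

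In the setting of Theorem \ref{thm:Wr}, write $Y_0=G(y)y^\Theta$ near infinity. Define $d_k\in K$ by
\begin{equation}\label{eq:dk}
(1-t/y)^\nu(1-1/y)^\nu\,G_{--}(y)=1+\sum_{k\ge1}d_k\,y^{-k}.
\end{equation}

\begin{prop}\label{prop:ODE}
The functions $\tau_0,\dots,\tau_{p-1}$ form a basis of solutions of the equation
\begin{equation}\label{eq:ODE}
\big(\mathcal D_p+d_1\mathcal D_{p-1}+\dots+d_p\big)\,\tau=0 .
\end{equation}
\end{prop}

\begin{proof}
The frame $Y=(y(y-t)(y-1))^{-\nu}Y_0$ has the exponents \eqref{eq:exponents} at the finite points. So $\Psi Y^{-1}$ is a polynomial in $y$. Since $\det G=1$, its first component is
\[
(y(y-t)(y-1))^\nu\big(\Psi^+y^{-\theta_\infty}G_{--}-\Psi^-y^{\theta_\infty}G_{-+}\big).
\]
By \eqref{eq:exponents} the second term is $O(y^{-2})$. The first term is $y^{p-1}$ times the product of $\sum f_ky^{-k}$ and \eqref{eq:dk}. The vanishing of the coefficient of $y^{-1}$ is \eqref{eq:ODE}. This equation has order $p$, and the $\tau_j$ are linearly independent.
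\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Wr}]
Put $\omega=(p^2-1)/6$ and $E=(2t-1)\theta_t^2+\theta_1^2+\theta_\infty^2-\theta_0^2$. Compute the coefficient of $y^{-3}$ in $\frac12\tr(\partial_yY_0\,Y_0^{-1})^2$ in two ways, from $G$ and from the residues. This gives
\[
2\theta_\infty\big(d_1+\nu(1+t)\big)=\zeta+E .
\]
Equations \eqref{eq:rec} for $k<p$, together with \eqref{eq:ODE}, form a closed first order system for $f_0,\dots,f_{p-1}$. Let $W=\det(\mathcal D_k\tau_j)_{k,j=0}^{p-1}$. Liouville's formula gives
\[
t(t-1)\,\frac{W'}W=\sum_{k=0}^{p-1}J_k-U_p\,d_1 .
\]
We have $U_p=-2\theta_\infty$ and
\[
\sum_{k=0}^{p-1}U_k=-2\nu\theta_\infty-\omega,\qquad
\sum_{k=0}^{p-1}J_k=(1+t)(2\nu\theta_\infty+\omega)-p\nu+2\nu^2t-E .
\]
Hence $t(t-1)W'/W=\zeta+(1+t)\omega-p\nu+2\nu^2t$.

On the other hand, $W$ is a nonzero constant times $(t(t-1))^{p\nu}\Wr(\tau_0,\dots,\tau_{p-1})$. Using $2\nu(\nu-p)=-3\omega$, we obtain
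\[
t(t-1)\frac{d}{dt}\log\Wr(\tau_0,\dots,\tau_{p-1})=\zeta-\omega(2t-1).
\]
By \eqref{eq:zeta} this is \eqref{eq:Wr}.
\end{proof}

In terms of single conformal blocks, \eqref{eq:Wr} is a $p$-linear relation with a sum over the root lattice $A_{p-1}$. For $p=2$ it has the form of the half-integer blowup relation used in \cite{BS18}.

\begin{cor}
Let $p'=1$ and $\varrho_i=i-\frac{p+1}2$. With the same external momenta on both sides,
\begin{multline*}
\sum_{\substack{m\in\Z^p\\ m_1+\dots+m_p=0}}\Wr\big(\cZ(\sg+\varrho_1+pm_1|t),\dots,\cZ(\sg+\varrho_p+pm_p|t)\big)\\
=\mathrm{const}\cdot\big(t(1-t)\big)^{-(p^2-1)/6}\,\cZ_{c=1}(\sg|t).
\end{multline*}
\end{cor}

\begin{proof}
Take a generic solution of Painlev\'e VI, with irrational parameter $\sg$ in \eqref{eq:GIL}. Theorem \ref{thm:Wr} applies with $\sg-\nu$ in place of $\sg$. Expand both sides of \eqref{eq:Wr}, and compare the terms whose exponents lie in $\sg^2-\theta_0^2-\theta_t^2+\Z$. The coefficients are meromorphic in $\sg$, so the identity extends to other $\sg$.
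\end{proof}

\section{Discussion}\label{sec:disc}

\paragraph{Determinant in the general case.} We expect that $\det\mathsf T$ in \eqref{eq:KZ} is always the $N^{g-1}$-th power of the isomonodromic tau function, up to powers of $z_i-z_k$ and an element of $K$. Beyond $c=1$, we have proven this only for $p'=1$, $g=1$.

\paragraph{Connection problem.} Definition \ref{def:RH} uses the channel only to parametrize the monodromy. For $g=1$, suppose that $\rho$ is generic also in the channel $t\to1$. Then the Fourier series at $t=0$ and at $t=1$ are two bases of the same space. So they are related by an $N\times N$ matrix independent of $t$. It would be interesting to compute this matrix, and to compare it with the kernels of \cite{RT25} and with representations of skein algebras \cite{BW16}.

\paragraph{$q$-deformation and higher rank.} The $c=-2$ relations of \cite{BS18} have $q$-difference versions. This suggests an analog of Theorem \ref{thm:main} for 5d Nekrasov functions with $q_1^pq_2^{p'}=1$, and an analog of \eqref{eq:Wr} with a difference Wronskian. The same question can be asked for $W$-algebras of higher rank. The first step would be to construct the corresponding field $\psi$.

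\appendix
\section{Some special functions}\label{app}

\paragraph{Double gamma function.}
The Barnes function $\Gamma_2(x)=\Gamma_2(x|p,p')$ satisfies $\Gamma_2(x)/\Gamma_2(x+p)=(2\pi)^{-1/2}(p')^{x/p'-1/2}\,\Gamma(x/p')$. We use the entire function
\begin{equation}\label{eq:G}
\sG(x)=1/\Gamma_2\big(x+\tfrac{p+p'}2\big),
\end{equation}
whose zeros lie in $\frac12\Z$. Applying the shift relation $p'$ times gives
\begin{equation}\label{eq:gamma}
\gamma(x):=\frac{\sG(x+N/2)}{\sG(x-N/2)}=(2\pi)^{-p'/2}\,(p')^{x}\prod_{|k|\le(p'-1)/2}\Gamma\Big(\frac12+\frac{x+kp}{p'}\Big).
\end{equation}
The integers $kp$ run over all residues modulo the odd number $p'$, and their sum is zero. So $\prod_k2\cos\frac{\pi(x+kp)}{p'}=2\cos\pi x$, and Euler's reflection formula gives
\begin{equation}\label{eq:refl}
\gamma(x)\gamma(-x)=\frac1{2\cos\pi x} .
\end{equation}

\paragraph{Hypergeometric function of several variables.}
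Kaneko \cite{K93} showed that the series in Jack polynomials $F={}_2F_1^{(1/\kappa)}(\sa,\sfb;\sfc;y_1,\dots,y_m)$ satisfies, for each $i$,
\begin{multline}\label{eq:Kaneko}
y_i(1-y_i)\partial_i^2F+\big(\sfc-(m-1)\kappa-(\sa+\sfb+1-(m-1)\kappa)y_i\big)\partial_iF\\
+\kappa\sum_{j\ne i}\frac{y_i(1-y_i)\partial_iF-y_j(1-y_j)\partial_jF}{y_i-y_j}=\sa\sfb\,F .
\end{multline}
For generic $\sfc$ it is the only symmetric formal power series solution with $F(0)=1$. Indeed, let $F_d$, $d>0$, be the lowest homogeneous part of the difference of two such solutions. Then $\sfc\,\partial_iF_d$ equals a linear expression in $F_d$ independent of $\sfc$, and for generic $\sfc$ this forces $F_d=0$.

On the diagonal there is an Euler integral \cite[Sec.~13.1]{Fo10}. Namely, $F(y,\dots,y)$ is the average of $\prod_i(1-yt_i)^{-\sfb}$ with respect to the normalized density
\[
\prod_it_i^{\sa-(m-1)\kappa-1}(1-t_i)^{\sfc-\sa-(m-1)\kappa-1}\prod_{i<j}|t_i-t_j|^{2\kappa}
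\]
on $[0,1]^m$. Suppose that $\sfb>0$, $\sa-\sfb>(m-1)\kappa$ and $\sfc-\sa>(m-1)\kappa$. Then dominated convergence and Selberg's formula give
\begin{equation}\label{eq:limit}
\lim_{y\to-\infty}(-y)^{m\sfb}F(y,\dots,y)=\prod_{j=0}^{m-1}\frac{\Gamma(\sa-\sfb-j\kappa)\,\Gamma(\sfc-j\kappa)}{\Gamma(\sa-j\kappa)\,\Gamma(\sfc-\sfb-j\kappa)} .
\end{equation}

\end{document}
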